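\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Conn}{\mathcal{C}}
\newcommand{\Hod}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sad}{\mathcal{S}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
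\renewcommand{\thebigthm}{\Alph{bigthm}}

\begin{document}

\title[Transcendence of holonomy]{Transcendence of the holonomy of\\ complex projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq2$ with fundamental group $\Pi$. The irreducible holomorphic $\SL_2(\C)$-connections on $X$ are parameterized by a smooth algebraic variety $\Conn(X)$ of dimension $N=6g-6$, and the irreducible characters of $\Pi$ by a second such variety $\X(\Pi)$. The \emph{holonomy map} $\hol:\Conn(X)\to\X(\Pi)$ is biholomorphic but not algebraic. Once a spin structure is chosen, the complex projective structures on $X$ form a subvariety of $\Conn(X)$, which the Schwarzian derivative identifies with the space $Q(X)$ of holomorphic quadratic differentials.

In this paper we ask which algebraic equations, and which algebraic differential equations, the holonomy map satisfies on a subvariety $A\subset\Conn(X)$. (Subvarieties are algebraic, irreducible and locally closed.) Our answer is in terms of the quadratic differentials that describe $A$ at infinity, its \emph{leading terms}. When $A\subset Q(X)$, these are the nonzero limits of sequences $\epsilon_n\phi_n$ with $\phi_n\in A$ and $\epsilon_n\to0$ in $\C$. The general definition is in Section \ref{sec:leading}.

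Dumas and Kent showed that $\hol(Q(X))$ is Zariski dense \cite{DK}. On a general surface, a single algebraic curve is already enough:

\begin{bigthm}\label{thm:A}
For each $g\geq2$ there is a proper closed algebraic subset $\mathcal B$ of the moduli space $\M_g$ with the following property. If $X\notin\mathcal B$ and $A\subset\Conn(X)$ is a subvariety that has a leading term with simple zeros, then $\hol(A)$ is Zariski dense in $\X(\Pi)$. In fact the graph of $\hol|_A$ is Zariski dense in $A\times\X(\Pi)$.
\end{bigthm}

This is a nonabelian theorem of Ax--Lindemann type. For connections of rank one the holonomy map is an exponential, and the corresponding questions are answered by the work of Ax \cite{Ax} and Simpson \cite{S1}.

The exponential satisfies a differential equation. In rank two the holonomy map behaves instead like the Gamma function in H\"older's theorem. Let $\Q_g$ be the moduli space of holomorphic quadratic differentials with simple zeros, with its action of $\GL_2^+(\R)$.

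\begin{bigthm}\label{thm:B}
Let $X$ be arbitrary, let $\phi_0\in Q(X)$, and let $\phi\in Q(X)$ have simple zeros and dense orbit in $\Q_g$. If $F_1,\dots,F_r$ are algebraically independent regular functions on $\X(\Pi)$, then the entire functions
$$\tau\mapsto F_i(\hol(\phi_0+\tau\phi))$$
and their derivatives of all orders are algebraically independent over $\C(\tau)$.
\end{bigthm}

In particular, the trace of a nontrivial element of $\Pi$ satisfies no algebraic differential equation along such a line. For every $X$, the hypothesis on $\phi$ holds outside a countable union of proper subvarieties of $Q(X)$. For very general $X$ it holds for all $\phi$ with simple zeros.

In more than one variable there is a differential equation. The Goldman symplectic form $\Omega$ of $\X(\Pi)$ pulls back to an algebraic form $\Omega_\dR$ on $\Conn(X)$, and this form vanishes on $Q(X)$ \cite{Kawai}. We show that there is no other equation.

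\begin{bigthm}\label{thm:C}
For every $X$ and every $k\geq0$, the $k$-jets of $\hol:Q(X)\to\X(\Pi)$ are Zariski dense in the variety of $k$-jets of Lagrangian immersions. The $k$-jets of $\hol:\Conn(X)\to\X(\Pi)$ are Zariski dense in the variety of $k$-jets of symplectic maps.
\end{bigthm}

These three results are cases of one statement. When discussing jets we replace a subvariety $A$ by its smooth locus. Let $\J^k(A)$ be the variety of $k$-jets of immersions $F:(A,a)\to\X(\Pi)$, with $a\in A$, such that $F^*\Omega$ and $\Omega_\dR|_A$ have the same $(k-1)$-jet at $a$. For $k=0$ this means $A\times\X(\Pi)$.

\begin{bigthm}\label{thm:D}
For each $g\geq2$ and $k\geq0$ there is a subset $\E_k\subset\Q_g$, which is a finite union of proper $\GL_2^+(\R)$-orbit closures, with the following property. If a subvariety $A\subset\Conn(X)$ has a leading term in $\Q_g\setminus\E_k$, then the $k$-jets of $\hol|_A$ are Zariski dense in $\J^k(A)$.
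\end{bigthm}

Both restrictions on the leading term reflect real exceptions. If $X$ is hyperelliptic and $g\geq3$, the projective structures invariant under the involution have leading terms with simple zeros, but their holonomy lies in a proper subvariety. On every $X$, the connections induced from rank one on an unramified double cover have dihedral holonomy, and their leading terms have zeros of even order. We do not classify the exceptions. In particular we prove nothing about a subvariety all of whose leading terms have multiple zeros.

\subsection*{Beyond the Morgan--Shalen boundary}

In \cite{D}, Dumas showed that the growth of the holonomy along a divergent sequence in $Q(X)$ is governed by the flat geometry of its projective limit $\phi$. Cao and Tan have since studied the resulting boundary points when $\phi$ has multiple zeros \cite{CT}. The growth rates in question are real parts of periods of $\sqrt\phi$. If the periods are linearly independent over $\mathbb Q$, Zariski density follows by comparing growth rates. This criterion fails on a dense set of directions, and growth rates cannot distinguish a trace from an exponential, so they say nothing toward Theorem \ref{thm:B}.

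The missing information is exponentially small. To each cycle $\gamma$ on the double cover defined by $\sqrt\phi$ we attach its \emph{Voros symbol} $V_\gamma$, a function of a large parameter $t$ that is defined up to an exponentially small relative error. Suitable traces represent these symbols. As $\arg t$ passes the direction of a saddle connection, the best representatives of $V_\gamma$ jump. If no parallel saddle connection is as short, we compute the jump and show that it gives a derivation preserving all algebraic relations among the symbols and their derivatives.

It remains to find enough such saddle connections. The condition that there are too few is closed and $\GL_2^+(\R)$-invariant, so the theorems of Eskin, Mirzakhani and Mohammadi \cite{EMM} and Filip \cite{F1,F2,F3} apply to it. This is the source of the set $\E_k$.

\subsection*{Comparison with other techniques}

The jump we compute is the first term of a formula of Voros \cite{V} and Delabaere, Dillinger and Pham \cite{DDP}. Its derivation from a Pl\"ucker relation follows Gaiotto, Moore and Neitzke \cite{GMN}; see also \cite{IN}. In those works the differential has poles, at which its generic trajectories end. On a compact surface the trajectories recur. We avoid this difficulty by working to a fixed exponential accuracy, which requires only segments of bounded length, no Borel summation, and no analysis at the turning points.

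The principle that Stokes operators preserve algebraic relations is that of Ramis's density theorem \cite[Ch.~8]{PS} and of \'Ecalle's alien calculus \cite{Ec}. Our substitute for it, Lemma \ref{lem:watson}, is a variant of the relative Watson lemma of Malgrange and Ramis \cite{MR}. A relative of Theorem \ref{thm:C} is the theorem of Cantat and Loray \cite{CL} on the Malgrange groupoid of the sixth Painlev\'e equation. There the surface varies, and the proof uses the dynamics of the mapping class group. Here $X$ is fixed and arbitrary.

\subsection*{Outline}

Section \ref{sec:background} contains background on connections and the results we need about saddle connections. Voros symbols are constructed in Section \ref{sec:voros}, and their jump is computed in Section \ref{sec:jump}. In Section \ref{sec:final} we study the ideal of relations among them and prove the main theorems.

\section{Connections and quadratic differentials}\label{sec:background}

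\subsection{The moduli spaces}

The variety $\X(\Pi)$ is smooth and irreducible. With a suitable normalization of $\Omega$, the Poisson bracket of the traces of two transverse loops $a,b$ is
\begin{equation}\label{eqn:goldman}
\{\tr\rho(a),\tr\rho(b)\}=\sum_{x\in a\cap b}\varepsilon_x\Bigl(\tr\bigl(\rho(a_x)\rho(b_x)\bigr)-\tfrac12\tr\rho(a)\tr\rho(b)\Bigr),
\end{equation}
where $\varepsilon_x$ is the sign of the intersection and $a_x,b_x$ are the loops based at $x$ \cite{G}. The form $\Omega_\dR$ is algebraic because it is the cup product pairing in the algebraic de Rham cohomology of the adjoint bundle.

An \emph{$\hbar$-connection} is defined like a holomorphic connection, but with the Leibniz term multiplied by $\hbar\in\C$. For $\hbar=0$ it is a Higgs bundle $(E,\Phi)$. Simpson \cite{S2,S3} constructed a quasiprojective moduli space $\Hod$ of semistable $\hbar$-connections with group $\SL_2(\C)$. Division by $\hbar$ identifies its stable points over $\hbar\neq0$ with $\C^*\times\Conn(X)$. Near a stable point, $\Hod$ is smooth over the $\hbar$-line and carries a local universal family.

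Thus near a stable Higgs bundle $(E,\Phi)$ we have algebraic local coordinates $(\hbar,z)\in\C\times\C^N$ centered at that point. After trivializing the family of underlying smooth bundles, the flat connection with coordinates $(\hbar,z)$, $\hbar\neq0$, is
\begin{equation}\label{eqn:family}
\nabla_0+\hbar^{-1}\bigl(\Phi+\Psi(\hbar,z)\bigr).
\end{equation}
Here $\nabla_0$ is a fixed smooth connection, and $\Psi$ is a smooth $\mathfrak{sl}(E)$-valued $1$-form that depends holomorphically on $(\hbar,z)$ and vanishes at $(0,0)$.

\subsection{Leading terms and ends}\label{sec:leading}

Let $A\subset\Conn(X)$ be a subvariety of dimension $d$, and let $\overline A$ be the closure of $\C^*\times A$ in $\Hod$. A \emph{leading term} of $A$ is a nonzero differential $\phi=-\det\Phi$ with $(E,\Phi)\in\overline A$. The leading terms form a cone.

The projective structures extend to a closed subvariety $\C\times Q(X)$ of $\Hod$. In it, $(\hbar,\psi)$ corresponds to the structure with Schwarzian $\psi/\hbar^2$, and $(0,\psi)$ is a Higgs bundle with $-\det\Phi=-\psi/2$. So for $A\subset Q(X)$ we recover the definition in the introduction.

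If $\phi$ has simple zeros, then $\Phi$ preserves no line subbundle, so $(E,\Phi)$ is stable. In this case we can approach it within $A$ as follows.

\begin{lem}\label{lem:end}
Let $A'$ be a dense Zariski open subset of the smooth locus of $A$. There are an integer $m\geq1$ and a holomorphic map $z(u,\xi)$, defined near $0\in\C\times\C^d$, such that:
\begin{enumerate}
\item[(i)] $z(0,\xi)=0$;
\item[(ii)] for $u\neq0$, the connection with coordinates $(u^m,z(u,\xi))$ lies in $A'$, and $\xi$ is a local coordinate on $A'$;
\item[(iii)] regular functions on $A'$ pull back to meromorphic functions of $(u,\xi)$, with poles only on $u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Blow up the point $(E,\Phi)$ in $\overline A$ and normalize. Near a general point of an exceptional divisor, the resulting variety is smooth and the complement of the divisor maps into $\C^*\times A'$ by a local isomorphism. Choose local coordinates $(u,\xi)$ there in which the divisor is $u=0$ and $\hbar=u^m$.
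\end{proof}

We call such a family an \emph{end} of $A$.

\subsection{The double cover}

Let $\phi$ have simple zeros. Let $\Sigma\to X$ be the branched double cover on which $\phi=\lambda^2$ for a holomorphic $1$-form $\lambda$. We write $p\mapsto\bar p$ for the covering involution, which changes the sign of $\lambda$, and $\Sigma^\circ$ for the complement of the ramification points.

Let $H\subset H_1(\Sigma,\mathbb Q)$ be the anti-invariant subspace. It has dimension $N$, and the intersection form $\langle\,,\rangle$ is nondegenerate on it. For a cycle $\gamma$ put
$$\gamma^-=\tfrac12(\gamma-\bar\gamma)\in H,\qquad Z_\gamma=\int_\gamma\lambda.$$

A nonconstant piecewise $C^1$ path $c$ in $\Sigma^\circ$ is \emph{$\alpha$-rising} if $\re(e^{i\alpha}\lambda(\dot c))>0$ on each closed piece. This condition is open in $c$ and in $\alpha\in\R$. If $c$ is $\alpha$-rising from $p$ to $q$, then the reverse of $\bar c$ is $\alpha$-rising from $\bar q$ to $\bar p$.

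\begin{lem}\label{lem:loops}
For some $\alpha_0$ there are $\alpha_0$-rising loops $\delta_1,\dots,\delta_N$ such that the classes $\delta_i^-$ form a basis of $H$.
\end{lem}

\begin{proof}
Choose $\alpha_0$ so that the translation surface $(\Sigma,e^{i\alpha_0}\lambda)$ has no horizontal saddle connection. Its horizontal flow is then minimal \cite{MT}, so any point of $\Sigma^\circ$ can be joined to any other by a rising path. Every loop is homotopic to a concatenation of rising paths and reverses of rising paths. Replacing the reverse of a rising path $c$ by a rising path $c'$ with the same endpoints changes the homology class by the rising loop $cc'$. Hence rising loops generate $H_1(\Sigma,\Z)$.
\end{proof}

After a perturbation, the projections of the $\delta_i$ to $X$ are pairwise transverse.

\subsection{Orbit closures}

The class of $\lambda$ in $H^1(\Sigma,\C)^-$ gives local \emph{period coordinates} on the connected orbifold $\Q_g$. We use three results, applied to the locus of double covers $(\Sigma,\lambda)$.
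\begin{enumerate}
\item[(O1)] A closed $\GL_2^+(\R)$-invariant subset of $\Q_g$ is a finite union of orbit closures. Each of these is an immersed submanifold, given locally in period coordinates by $W\otimes\C$ for a real subspace $W$ \cite{EMM}. There are countably many orbit closures \cite{W}.
\item[(O2)] Each orbit closure is algebraic, and $W\otimes\C$ is the sum of its intersections with $H^{1,0}(\Sigma)$ and $H^{0,1}(\Sigma)$ \cite{F1,F2}.
\item[(O3)] The monodromy group of $H$ over $\Q_g$ is Zariski dense in $\Sp(H)$ \cite[Cor.~1.7]{F3}.
\end{enumerate}

\begin{lem}\label{lem:half}
Let $\mathcal N\neq\Q_g$ be an orbit closure. Then its image in $\M_g$, and its intersection with each $Q(X)$, have dimension less than $3g-3$.
\end{lem}

\begin{proof}
The derivative of the period coordinates along $Q(X)$ is $\dot\phi\mapsto\dot\phi/2\lambda$, an isomorphism onto $H^{1,0}(\Sigma)^-$. By (O2), the kernel of the derivative of $\mathcal N\to\M_g$ therefore has dimension $\frac12\dim\mathcal N$ at every point. So the fibers and the image both have dimension $\frac12\dim\mathcal N<3g-3$.
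\end{proof}

\subsection{Isolated saddle connections}

Call a saddle connection $s$ of $\phi$ \emph{isolated} if its endpoints are distinct and every other saddle connection parallel to $s$ is strictly longer. Its preimage in $\Sigma$ is a simple closed curve $\hat s$. With either orientation this curve defines a class in $H$, and $|Z_{\hat s}|$ is twice the length of $s$. Let $\Sad(\phi)\subset H$ be the set of these classes. We define
$$\E_k=\{\phi\in\Q_g : \text{some nonzero polynomial of degree}\leq k+1\text{ vanishes on }\Sad(\phi)\}.$$

\begin{thm}\label{thm:exceptional}
The set $\E_k$ is a finite union of proper orbit closures.
\end{thm}

\begin{proof}
The action of $\GL_2^+(\R)$ preserves parallelism and ratios of parallel lengths, so it preserves isolation. Isolation is also an open condition. Indeed, suppose that $s$ persists as $s_n$ on $\phi_n\to\phi$, and that $s_n'$ is parallel to $s_n$ and no longer. A subsequence of $s_n'$ converges to a chain of saddle connections parallel to $s$, of total length at most that of $s$. This chain must be $s$, so $s_n'=s_n$ for large $n$.

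Next we check that isolated saddle connections exist on some surface. There is a differential with one double zero and all other zeros simple \cite{MS}. Perturb it so that the double zero splits in two. A sufficiently short saddle connection of the perturbed differential lies in a small disk containing the two new zeros. In a disk, geodesics are determined by their endpoints and there are no geodesic loops \cite[\S14]{St}. So the shortest path between the two zeros is shorter than every other saddle connection, and it is isolated.

Let $I_\phi$ be the space of polynomials of degree at most $k+1$ on $H\otimes\C$ that vanish on $\Sad(\phi)$. It is cut out by finitely many elements of $\Sad(\phi)$, so $I_\psi\subset I_\phi$ for $\psi$ near $\phi$. Hence the set $U$ on which $\dim I_\phi$ is minimal is open and invariant, and $I_\phi$ is locally constant on $U$.

By (O1), the complement of $U$ is a finite union of proper orbit closures. It has real codimension at least two, so $U$ is dense and has the same monodromy group as $\Q_g$. By (O3), the common zero set of $I_\phi$ is $\Sp(H\otimes\C)$-invariant for $\phi\in U$. By the preceding paragraphs it contains a nonzero vector for some $\phi\in U$. Since the symplectic group is transitive on nonzero vectors, $I_\phi=0$ on $U$. Thus $\E_k=\Q_g\setminus U$.
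\end{proof}

\section{Voros symbols}\label{sec:voros}

From now on we fix a subvariety $A$, a leading term $\phi$ with simple zeros, and an end as in Lemma \ref{lem:end}. We put $t=1/\hbar=u^{-m}$ and regard $\arg t$ as a real number, so that $t$ determines $u$. The holonomy of the connection with parameters $(t,\xi)$ is denoted by $\rho$.

\subsection{Tame and negligible functions}

A statement holds \emph{near $\alpha$} if it holds on some set
$$|t|>R,\qquad |\arg t-\alpha|<\epsilon,\qquad|\xi|<\epsilon.$$
A holomorphic function is \emph{tame} near $\alpha$ if $|f|\leq e^{o(|t|)}$ on such a set. It is \emph{negligible} if $|f|\leq e^{-c|t|}$ there for some $c>0$. By Cauchy's estimates, both properties pass to derivatives in $\xi$.

We use the following consequence of the Phragm\'en--Lindel\"of principle \cite[Ch.~5]{Boas}. If a function of $t$ is tame on an open sector and decays exponentially along one ray of the sector, then it is negligible near every direction of the sector.

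\begin{lem}\label{lem:propagate}
For each $\alpha\in\R$, let $f_\alpha$ be a tame function of $t$ near $\alpha$. Suppose that $f_\beta-f_\alpha$ is negligible near $\beta$ whenever $\beta$ is sufficiently close to $\alpha$. If one $f_\alpha$ is negligible, then all are.
\end{lem}

\begin{proof}
The set of $\alpha$ for which $f_\alpha$ is negligible is open. By the preceding remark it is also closed.
\end{proof}

\subsection{WKB solutions}

For $p\in\Sigma^\circ$, let $E_p$ be the eigenline on which $\Phi$ acts by $-\lambda(p)$. The pullback of $E$ to $\Sigma^\circ$ splits as $E_p\oplus E_{\bar p}$, and we write sections accordingly as $y=(y_1,y_2)$. By \eqref{eqn:family}, a flat section satisfies
\begin{equation}\label{eqn:ode}
dy=t\left(\begin{pmatrix}\lambda&0\\0&-\lambda\end{pmatrix}+O(u)\right)y
\end{equation}
in local unit frames, uniformly on compact subsets of $\Sigma^\circ$. Its \emph{slope} $r=y_2/y_1$ therefore satisfies
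\begin{equation}\label{eqn:riccati}
dr=t\bigl(-2\lambda r+O(u)(1+|r|^2)\bigr).
\end{equation}

A flat section that depends holomorphically on $(t,\xi)$ near $\alpha$ is a \emph{WKB solution at $p$} if $y_1\neq0$ and $r=O(u)$ on a neighborhood of $p$. In that case $d\log y_1=t(\lambda+O(u))$.

\begin{lem}\label{lem:wkb}
The following hold near $\alpha$.
\begin{enumerate}
\item[(i)] Let $c$ be $\alpha$-rising from $p$ to $q$, and let $y$ be the flat section whose value at $p$ is a fixed nonzero vector of $E_p$. Then $y$ is a WKB solution at every point of $c$ after the initial one, and
$$\log|y_1(q)|=\re\Bigl(t\int_c\lambda\Bigr)+O(tu).$$
\item[(ii)] The slopes of two WKB solutions at $p$ differ by a negligible function, uniformly near $p$.
\item[(iii)] Parallel transport along any path $c$ in $\Sigma^\circ$ has norm at most $\exp\bigl(\int_c|\re(t\lambda)|+O(tu)\bigr)$.
\end{enumerate}
\end{lem}

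\begin{proof}
Along a rising path, $\re(t\lambda(\dot c))$ is bounded below by a positive multiple of $|t|$. By \eqref{eqn:riccati}, for a large constant $C$ the flow maps the disk $|r|\leq C|u|$ into its interior. The points near a noninitial point of $c$ are the endpoints of a compact family of rising paths starting at $p$. This proves (i).

The difference of two slopes that are $O(u)$ satisfies
$$d(r-r')=t(-2\lambda+O(u))(r-r').$$
Integrating along rising segments of a fixed length that end near $p$ gives (ii). Part (iii) is Gronwall's inequality for \eqref{eqn:ode}.
\end{proof}

By (i), every point of $\Sigma^\circ$ has a WKB solution near every $\alpha$.

\subsection{The symbols}

Let $y$ be a WKB solution at all points of an arc from $q$ to $q'$. The \emph{transport} defined by $y$ is the isomorphism $E_q\to E_{q'}$ taking $y_1(q)$ to $y_1(q')$.

Cut a loop $\gamma$ in $\Sigma^\circ$ into arcs, choose such a solution on each arc, and compose the transports. The result is a holomorphic function of $(t,\xi)$ near $\alpha$. We say that this function \emph{represents the Voros symbol $V_\gamma$} near $\alpha$, and we say the same of its product with any factor $1+\text{(negligible)}$. Identities between symbols are understood up to such factors.

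\begin{lem}\label{lem:symbols}
\mbox{}
\begin{enumerate}
\item[(i)] The symbol $V_\gamma$ is independent of the choices and is multiplicative in $\gamma\in H_1(\Sigma^\circ,\Z)$. We have $V_\gamma=\exp(tZ_\gamma+O(tu))$. A representative near $\alpha$ is also one near all nearby directions.
\item[(ii)] Up to sign, $V_\gamma$ depends only on the class of $\gamma$ in $H_1(\Sigma,\Z)$. Up to negligible functions, the derivatives of $\log V_\gamma$ in $\xi$ are linear functions of $\gamma^-\in H$.
\item[(iii)] If $\delta$ is an $\alpha$-rising loop, then $\tr\rho(\delta)$ represents $V_\delta$ near $\alpha$. If $\delta$ is based at $p$, then $\rho(\delta)/\tr\rho(\delta)$ converges to the projection onto $E_p$ along $E_{\bar p}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The form $d\log y_1$ is an affine function of the slope, with coefficients $O(t)$. By Lemma \ref{lem:wkb}(ii), changing the solution on an arc changes the transport by a factor $1+\text{(negligible)}$. A loop in a disk that carries a single WKB solution has trivial transport, which gives homotopy invariance. The remaining assertions follow from the definition.

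(ii) Let $y$ and $y'$ be WKB solutions along an arc and along its image under the involution, with slopes $r$ and $r'$. The constant $y\wedge y'$ equals $(1-rr')\,y_1\wedge y_1'$. The product of the two transports is thus the ratio of the values of $1-rr'$ at the ends of the arc. Around a loop these ratios cancel up to negligible errors, so $V_\gamma V_{\bar\gamma}=1$.

A small loop $\gamma$ around a ramification point is homotopic to $\bar\gamma$. So $V_\gamma^2=1$, and therefore $V_\gamma=\pm1$. Such loops generate the kernel of $H_1(\Sigma^\circ)\to H_1(\Sigma)$, which proves the first claim. The second follows from $V_\gamma^2=\pm V_{\gamma-\bar\gamma}$.

(iii) Going around $\delta$ maps the disk $|r|\leq C|u|$ into its interior, so $\rho(\delta)$ has an eigenline of slope $O(u)$. The corresponding flat section is a WKB solution along $\delta$. Its eigenvalue $\mu$ thus represents $V_\delta$. Since $\mu$ is exponentially large, $\tr\rho(\delta)=\mu(1+\mu^{-2})$ represents $V_\delta$ as well. The same argument for the reverse of $\bar\delta$ shows that the other eigenline converges to $E_{\bar p}$.
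\end{proof}

The growth rate in (iii) is the one found for periodic flat geodesics in \cite{D}.

\subsection{Trace coordinates}

With the loops of Lemma \ref{lem:loops}, put $f_i=\tr\rho(\delta_i)$.

\begin{lem}\label{lem:immersion}
Near $\alpha_0$ and at $\xi=0$, the sum of the absolute values of the $d\times d$ minors of the matrix $(\partial\log f_i/\partial\xi_j)$ is at least $|t|^{-B}$, for some constant $B$.
\end{lem}

\begin{proof}
The estimates of this section use only that $z(u,\xi)$ is holomorphic and vanishes for $u=0$. They therefore apply to the family $z(u,0)+u\xi'$ with $\xi'\in\C^N$. By Cauchy's estimates, the square matrix $M=(\partial\log f_i/\partial z_j)$ is $O(t)$.

Divide \eqref{eqn:goldman} by $f_if_j$ and apply Lemma \ref{lem:symbols}(iii). An intersection point $x$ contributes $\varepsilon_x/2$ in the limit if $\delta_i$ and $\delta_j$ pass through the same point over $x$, and $-\varepsilon_x/2$ otherwise. Hence
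$$\{\log f_i,\log f_j\}\longrightarrow\tfrac12\langle\delta_i,\delta_j-\bar\delta_j\rangle=\langle\delta_i^-,\delta_j^-\rangle,$$
and the limit matrix is invertible.

The Poisson tensor of $\Omega_\dR$ is algebraic. In the coordinates $z$ it has poles only along $\hbar=0$, so it is bounded by a power of $|t|$. It follows that $|\det M|$ is bounded below by a power of $|t|$, and so $M^{-1}$ is polynomially bounded. Finally, $\partial z/\partial\xi$ is holomorphic in $u$ and has rank $d$ for $u\neq0$, so one of its minors is bounded below by a power of $|u|$. The lemma follows from the chain rule.
\end{proof}

\section{Crossing a saddle connection}\label{sec:jump}

Fix an isolated saddle connection $s$ and an orientation of $\hat s$. After multiplying $\lambda$ by a unit complex number, and $t$ by its inverse, we may assume that $Z_{\hat s}=2h>0$. Then $s$ is horizontal and has length $h$.

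\subsection{Brackets}

Let $U$ be a disk immersed in $X$. For a point $p\in\Sigma^\circ$ over a point of $U$, let $v_p$ be the flat section on $U$ whose value at that point is a fixed nonzero vector of $E_p$. Put $[p,q]=v_p\wedge v_q$. The Pl\"ucker relation reads
\begin{equation}\label{eqn:plucker}
\frac{[p,q'][p',q]}{[p,q][p',q']}=1+\frac{[p,p'][q',q]}{[p,q][p',q']}.
\end{equation}

Suppose that every point of an arc from $q$ to $q'$ can be reached from $p$ by an $\alpha$-rising path over $U$. Then $v_p$ is a WKB solution along the arc near $\alpha$. We call $p$ a \emph{source} for the arc. If we identify $E_q$ with $\C$ by pairing with the chosen vector of $E_{\bar q}$, the transport is
$$[p,\bar q']/[p,\bar q].$$

If $q$ and $q'$ can both be reached from $p$, then such an arc exists. Follow one rising path backward until close to $p$, cross to the other, and follow it forward. We always use arcs of this form when only the endpoints are specified.

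The \emph{rate} of a function $f$ is the infimum of the numbers $a$ such that $|f|\leq e^{a|t|}$ near $\alpha=0$. Lemma \ref{lem:wkb} gives two rules.
\begin{enumerate}
\item[(R1)] If $c$ is a $0$-rising path over $U$ from $p$ to $\bar q$, then $[p,q]^{\pm1}$ has rate $\pm\re\int_c\lambda$.
\item[(R2)] The rate of $[p,q]$ is at most $\int_c|\re\lambda|$, for any path $c$ in $U$ that avoids the zeros and joins the points under $p$ and $q$.
\end{enumerate}

\subsection{The jump}

For $\kappa>0$ put
$$\Theta_+=[-\tfrac\pi2-\kappa,\,\kappa],\qquad\Theta_-=[-\kappa,\,\tfrac\pi2+\kappa].$$

\begin{thm}\label{thm:jump}
For some $\kappa>0$ there are functions $V_i^\pm$, $1\leq i\leq N$, with the following properties. The function $V_i^\pm$ is holomorphic for large $|t|$ with $\arg t\in\Theta_\pm$, and it represents $V_{\delta_i}$ near every direction in $\Theta_\pm$. Near $\alpha=0$,
\begin{equation}\label{eqn:jump}
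\log(V_i^+/V_i^-)=\langle\delta_i,\hat s\rangle\,J+(\text{a function of rate less than }-2h),
\end{equation}
where $J$ represents $\pm V_{\hat s}^{-1}$.
\end{thm}

\begin{proof}
We construct $V^+$ by choosing sources that are joined to their arcs by straight segments whose directions lie in a compact subset of $(0,\pi/4)$. Such segments are $\alpha$-rising for all $\alpha\in\Theta_+$, if $\kappa$ is small. The resulting product of brackets is then a single holomorphic function that represents the symbol throughout $\Theta_+$. For $V^-$ we use directions in $(-\pi/4,0)$.

Choose $L>h$ so that $s$ is the only horizontal saddle connection of length at most $L$. We write $w$ for a local primitive of $\lambda$.

\smallskip
\emph{Step 1: Paths that avoid $\hat s$.}
Call $q\in\Sigma^\circ$ \emph{good} if the backward horizontal segment of length $L$ from $q$ contains no ramification point. The points that are not good lie on the outgoing horizontal separatrices, within distance $L$ of their origins. By the choice of $L$, these segments are the two arcs of $\hat s$ together with disjoint embedded arcs, each having one free end. So a path in $\Sigma^\circ\setminus\hat s$ with good endpoints is homotopic there, relative to its endpoints, to a path of good points.

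Given a path of good points, choose $\eta>0$ so small that the backward segments of its points have immersed flat neighborhoods of width $3\eta$ in $\Sigma^\circ$. Cut the path into arcs of diameter less than $\eta/2$. For an arc from $q$ to $q'$, take the sources $p^\pm$ with
$$w(p^\pm)=w(q)-L\mp i\eta.$$
For small $\eta$ these have the required directions. By \eqref{eqn:plucker}, the ratio of the two transports is
$$1+\frac{[p^+,p^-][\bar q',\bar q]}{[p^+,\bar q][p^-,\bar q']}.$$
By (R1) and (R2), the second term has rate at most $-2L+\eta$. This is less than $-2h$ for small $\eta$. Thus a good path contributes only to the error term of \eqref{eqn:jump}.

\smallskip
\emph{Step 2: An arc that crosses $\hat s$.}
Let $U$ be a thin immersed disk around the tree formed by $s$ and the four other horizontal prongs at its endpoints, each continued to length slightly more than $L$. By the choice of $L$, this disk contains no further zeros. Its double cover is an annulus with core $\hat s$.

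Choose $w$ so that one lift of $s$ is the segment $[0,h]$. Then $w$ extends to a coordinate on a slit rectangle $W$ over $U$. The region $W$ consists of thin strips above and below the segment $[-L,h+L]$, glued along $(0,h)$. For small $\eta$, consider the following points of $W$:
$$\begin{array}{lll}
a^+=-L+i\eta/2,\qquad&a^-=-L+2i\eta,\qquad&q_1=h/2+i\eta,\\[2pt]
b^+=-L-2i\eta,&b^-=-L-i\eta/2,&q_2=h/2-i\eta,\\[2pt]
q^+=h+L+2i\eta,\qquad&q^-=h+L-2i\eta.
\end{array}$$
The points $q_1$ and $q_2$ are good. The straight segments from $a^\pm$ to $q_1$ and $q^\pm$, and from $b^\pm$ to $q^\pm$ and $q_2$, lie in $W$ and have slopes of sign $\pm$. Those that cross the real axis do so at $h/2$.

Go from $q_1$ to $q^\pm$ with source $a^\pm$, and then to $q_2$ with source $b^\pm$. Since $W$ is simply connected, both paths are homotopic to the vertical arc from $q_1$ to $q_2$. Their transports are
$$\tau^\pm=\frac{[a^\pm,\bar q^\pm]}{[a^\pm,\bar q_1]}\cdot\frac{[b^\pm,\bar q_2]}{[b^\pm,\bar q^\pm]}.$$

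Write $a=a^+$ and $b=b^+$. By \eqref{eqn:plucker}, replacing $a^-$ by $a$ in $\tau^-$ changes it by the factor
$$1\pm\frac{[a^-,a][\bar q^-,\bar q_1]}{[a^-,\bar q_1][a,\bar q^-]}$$
or its inverse. There is a $0$-rising path in $W$ from $a$ to $q^-$. So the second term has rate at most
$$(L+h/2)-(L+h/2)-(2L+h)<-2h.$$
The same estimate allows us to replace $b^-$ by $b$. Up to errors of this size, \eqref{eqn:plucker} now gives
$$\frac{\tau^+}{\tau^-}=\frac{[a,\bar q^+][b,\bar q^-]}{[a,\bar q^-][b,\bar q^+]}=1+J,\qquad J=\frac{[a,b][\bar q^+,\bar q^-]}{[a,\bar q^-][b,\bar q^+]}.$$

\smallskip
\emph{Step 3: Identification of $J$.}
At the ramification point $w=0$ the total angle is $6\pi$, and the involution is the rotation by $3\pi$. The point $a$ lies close to the prong of angle $\pi$, and $b$ lies close to the prong of angle $-\pi$. So $\bar b$ lies close to the prong of angle $2\pi$. Passing through the sector between the angles $\pi$ and $2\pi$, we obtain a $0$-rising path over $U$ from $a$ to $\bar b$, along which $\re w$ increases by $2L$.

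In the same way, at the other end of $s$ there is a $0$-rising path from $\bar q^+$ to $q^-$, with increase $2L$. There are also $0$-rising paths from $a$ to $q^-$ and from $\bar q^+$ to $\bar b$, each with increase $2L+h$. Now write
$$-J=\frac{[a,b]}{[a,\bar q^-]}\cdot\frac{[\bar q^+,\bar q^-]}{[\bar q^+,b]}.$$
The first factor is the transport from $q^-$ to $\bar b$ with source $a$. The second is the transport from $\bar b$ back to $q^-$ with source $\bar q^+$. Hence $-J$ represents the symbol of a loop in the annulus over $U$. The class of this loop in $H_1(\Sigma,\Z)$ is a multiple of $\hat s$, and its period has real part $4L-2(2L+h)=-2h$. So the class is $-\hat s$, and $J$ represents $\pm V_{\hat s}^{-1}$. In particular $J$ has rate $-2h$.

\smallskip
\emph{Step 4: Conclusion.}
The curve $\hat s$ is nonseparating, because its period is nonzero. So the arc of Step 2 can be closed up by a good path to a loop $\gamma_0$ that meets $\hat s$ once. For this loop $\log(V^+/V^-)=J$, up to an error of rate less than $-2h$. For a loop disjoint from $\hat s$, only the error term occurs.

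These loops generate $H_1(\Sigma,\Z)$. By Lemma \ref{lem:symbols}, signed products of finitely many of their representatives give the functions $V_i^\pm$. Formula \eqref{eqn:jump} follows, after changing the sign of $J$ if $\langle\gamma_0,\hat s\rangle=-1$.
\end{proof}

\subsection{A Watson lemma}

The next lemma is the reason for making $\Theta_+\cup\Theta_-$ longer than $\pi$.

\begin{lem}\label{lem:watson}
Let $F_\pm(t)$ be holomorphic for large $|t|$ with $\arg t\in\Theta_\pm$, and negligible near every direction in $\Theta_\pm$. If $G=e^{2ht}(F_+-F_-)$ is tame near $0$, then it is negligible near $0$.
\end{lem}

\begin{proof}
Fix a large $t_0>0$ and write $\hat F(\zeta)=\int_{t_0}^\infty e^{t\zeta}F(t)\,dt$. Turning the ray of integration about $t_0$ to a direction $\alpha\in\Theta_\pm$ continues $\hat F_\pm$ to a half-plane $\re(e^{i\alpha}\zeta)<c$, where $c>0$. For $\alpha=\mp(\frac\pi2+\kappa)$ this half-plane contains $[0,\infty)$. So if $F=F_+-F_-$, then $\hat F$ continues holomorphically from a neighborhood of $0$ along the positive axis, and in particular to a neighborhood of $2h$.

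Since $G$ is tame, for some $\epsilon>0$ the function $\hat F$ also continues to the half-planes
$$\re\bigl(e^{i\alpha}(\zeta-2h)\bigr)<0,\qquad|\alpha|\leq\epsilon.$$
Let $\Gamma$ consist of the two rays from $2h+\epsilon'$ in the directions $\pm(\pi-\epsilon)/2$. For small $\epsilon'>0$, the two continuations together show that $\hat F$ is holomorphic on $\Gamma$ and to its left. Between the imaginary axis and $\Gamma$, integration along the rays $\alpha=\pm\epsilon$ gives $\hat F=O(|e^{t_0\zeta}|/|\zeta|)$ at infinity.

We may therefore move the contour in the Laplace inversion formula from the imaginary axis to $\Gamma$. For real $t>t_0+1$ we get
$$F(t)=\frac1{2\pi i}\int_\Gamma e^{-t\zeta}\hat F(\zeta)\,d\zeta=O\bigl(e^{-(2h+\epsilon')t}\bigr).$$
So $G$ decays exponentially along the positive axis, and hence is negligible near $0$.
\end{proof}

\section{Algebraic relations and the main theorems}\label{sec:final}

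\subsection{Symplectic jets}

Fix $k\geq0$ and put
$$D=\binom{d+k+1}{d}-1+(N-d)\binom{d+k}{d}.$$

\begin{lem}\label{lem:jets}
The variety $\J^k(A)$ is irreducible, and its fibers over $A$ have dimension $D$.
\end{lem}

\begin{proof}
This is clear for $k=0$. Consider the map that sends a linear injection of $\C^d$ into a symplectic vector space to the pullback of the symplectic form. It is a submersion, and by Witt's theorem its nonempty fibers are orbits of the symplectic group. So $\J^1(A)$ is smooth over $A\times\X(\Pi)$ with irreducible fibers.

Let $k\geq2$, and let $F$ be a map whose $(k-1)$-jet lies in $\J^{k-1}(A)$. The term of degree $k-1$ in $F^*\Omega-\Omega_\dR|_A$ is a closed $2$-form. Adding to $F$ a homogeneous term $v$ of degree $k$ changes this form by the exterior derivative of $\Omega(v,dF_0)$, where $dF_0$ is the linear part of $F$. Since $dF_0$ is injective, every closed $2$-form of degree $k-1$ arises in this way. Thus $\J^k(A)\to\J^{k-1}(A)$ is an affine bundle.

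It follows that $\J^k(A)$ is irreducible. Its codimension in the space of all $k$-jets is the dimension of the space of $(k-1)$-jets of closed $2$-forms. By the Poincar\'e lemma this is $d\binom{d+k}{d}-\binom{d+k+1}{d}+1$. Subtracting from $N\binom{d+k}{d}$ gives $D$.
\end{proof}

\subsection{The ideal of relations}

Let $\F$ be the field of germs of meromorphic functions at $u=0$, and put
$$R=\F\bigl[T_i^{\pm1},\,Y_{i,\nu}\bigr],\qquad1\leq i\leq N,\quad\nu\in\Z_{\geq0}^d,\quad1\leq|\nu|\leq k.$$
We grade $R$ by giving $T_i$ the weight $Z_{\delta_i}\in\C$, and $Y_{i,\nu}$ the weight $0$.

Let $V=(V_1,\dots,V_N)$ represent the symbols of the $\delta_i$ near $\alpha$. For $P\in R$, let $P(V)$ be the function of $t$ obtained by substituting $T_i=V_i$ and $Y_{i,\nu}=\partial_\xi^\nu\log V_i$ at $\xi=0$. If $P$ is homogeneous of weight $\omega$, then $e^{-t\omega}P(V)$ is tame. Up to a negligible function, it does not depend on the representatives.

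Call a homogeneous $P$ a \emph{relation} if $e^{-t\omega}P(V)$ is negligible. By Lemma \ref{lem:propagate}, this does not depend on $\alpha$. The relations span a proper homogeneous ideal $I\subset R$.

Put $\ell_i(\xi)=\sum_\nu Y_{i,\nu}\,\xi^\nu/\nu!$. For $\hat s=\sum_js_j\delta_j^-\in H$, define an $\F$-linear derivation $\Delta_s$ of $R$ by
\begin{equation}\label{eqn:derivation}
\Delta_sT_i=\langle\delta_i,\hat s\rangle\,T_i,\qquad
\Delta_sY_{i,\nu}=\langle\delta_i,\hat s\rangle\;\partial_\xi^\nu\Big|_{\xi=0}\exp\Bigl(-\sum_js_j\ell_j(\xi)\Bigr).
\end{equation}
It preserves weights.

\begin{thm}\label{thm:stable}
If $\hat s\in\Sad(\phi)$, then $\Delta_sI\subset I$.
\end{thm}

\begin{proof}
Rotate as in Section \ref{sec:jump}. Let $P$ be a relation of weight $\omega$, and put $F_\pm=e^{-t\omega}P(V^\pm)$, with $V^\pm$ as in Theorem \ref{thm:jump}. These functions are negligible throughout $\Theta_\pm$.

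By Lemma \ref{lem:symbols}(ii), the $\xi$-derivatives of $\log J$ agree with those of $-\sum_js_j\log V_j^-$, up to negligible functions. Differentiate \eqref{eqn:jump} in $\xi$ and apply Taylor's formula to $P$. Near $\alpha=0$ this gives
$$F_+-F_-=J\cdot\Bigl(e^{-t\omega}(\Delta_sP)(V^-)+\text{negligible}\Bigr).$$
Both $e^{2ht}J$ and its inverse are tame. By Lemma \ref{lem:watson}, the function $e^{-t\omega}(\Delta_sP)(V^-)$ is negligible. So $\Delta_sP$ is a relation.
\end{proof}

\begin{lem}\label{lem:dimension}
If $\phi\notin\E_k$, then there are $D$ of the variables $T_i,Y_{i,\nu}$ such that no nonzero polynomial in them lies in $I$.
\end{lem}

\begin{proof}
If $k\geq1$, Lemma \ref{lem:immersion} shows that some $d\times d$ minor of the matrix $(Y_{i,\nu})_{|\nu|=1}$ has no power in $I$. Choose a minimal prime $\mathfrak p\supset I$ that does not contain this minor. If $k=0$, choose any minimal prime over $I$.

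In characteristic zero, a derivation that preserves an ideal preserves its minimal primes \cite{Se}. So the $\Delta_s$ with $\hat s\in\Sad(\phi)$ induce $\F$-derivations of the fraction field $\K$ of $R/\mathfrak p$. The transcendence degree of $\K$ over $\F$ is the dimension of the space of such derivations. It therefore suffices to show that the $\Delta_s$ span a space of dimension $D$ over $\K$.

By \eqref{eqn:derivation}, the vector $(\Delta_sT_i/T_i,\ \Delta_sY_{i,\nu})$ is the $k$-jet at $\xi=0$ of
$$\Bigl(\sum_j\langle\delta_i^-,\delta_j^-\rangle\,s_j\,e^{-s\cdot\ell(\xi)}\Bigr)_{1\leq i\leq N}.$$
This jet is a polynomial in $(s_1,\dots,s_N)$ of degree at most $k+1$. Since $\phi\notin\E_k$, its values on $\Sad(\phi)$ have the same span as its coefficients. Up to the invertible matrix $-\langle\delta_i^-,\delta_j^-\rangle$, the displayed vector is the gradient of $x\mapsto e^{-s\cdot x}$ evaluated at $x=\ell(\xi)$. So the span is isomorphic to the space of $k$-jets of $(dP)\circ\ell$, where $P$ ranges over all polynomials on $\K^N$.

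For $k=0$ this space has dimension $N=D$. For $k\geq1$, the linear part of $\ell$ is injective by the choice of $\mathfrak p$. After a formal change of coordinates, $\ell$ is the inclusion $\K^d\subset\K^N$. Then $(dP)\circ\ell$ consists of an arbitrary closed $1$-form on $\K^d$ and $N-d$ arbitrary functions. The $k$-jets of these data form a space of dimension $D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}

The set $\E_k$ has the stated form by Theorem \ref{thm:exceptional}. Let $A$ have a leading term $\phi\in\Q_g\setminus\E_k$. The $k$-jets of $\hol|_A$ lie in $\J^k(A)$. Suppose that their Zariski closure $\mathcal Z$ is a proper subset. By Lemma \ref{lem:jets}, there is a dense open $A'\subset A$ over which the fibers of $\mathcal Z$ have dimension less than $D$. We may assume that $A'$ carries algebraic \'etale coordinates. Choose an end in $A'$ with leading term $\phi$.

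Along $\xi=0$, the $k$-jet of $\hol|_A$ is a point of $\mathcal Z$ whose coordinates are meromorphic functions of $t$ near $\alpha_0$. By Lemma \ref{lem:end}(iii), it lies over an $\F$-point of $A'$. Its coordinates therefore generate a field of transcendence degree less than $D$ over $\F$. By the chain rule, this field contains the functions $f_i$ and $\partial_\xi^\nu\log f_i$ for $1\leq|\nu|\leq k$. Hence $P(f)=0$ for some nonzero polynomial $P$ in the $D$ variables of Lemma \ref{lem:dimension}.

Write $P=\sum_\omega P_\omega$ as a finite sum of nonzero homogeneous parts. Choose $\alpha$ close to $\alpha_0$ so that the numbers $\re(e^{i\alpha}\omega)$ are distinct, and let $\omega$ give the largest. By Lemma \ref{lem:symbols}(iii), the traces $f_i$ represent the symbols near $\alpha$. The function
$$e^{-t\omega}P_\omega(f)=-\sum_{\omega'\neq\omega}e^{t(\omega'-\omega)}\cdot e^{-t\omega'}P_{\omega'}(f)$$
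is negligible there. So $P_\omega$ is a nonzero element of $I$ that involves only the chosen variables. This contradicts Lemma \ref{lem:dimension}. \qed

\subsection{Proof of Theorem \ref{thm:A}}

Let $\mathcal B$ be the Zariski closure of the image of $\E_0$ in $\M_g$. It is a proper subset by Theorem \ref{thm:exceptional}, (O2) and Lemma \ref{lem:half}. If $X\notin\mathcal B$, then no differential on $X$ lies in $\E_0$, and Theorem \ref{thm:D} applies with $k=0$. \qed

\subsection{Proof of Theorem \ref{thm:B}}

The line $A=\phi_0+\C\phi$ has $\phi$ as a leading term. Since the orbit of $\phi$ is dense, $\phi$ lies in no $\E_k$. A $2$-form on a curve vanishes, so $\J^k(A)$ is a dense open subset of the space of all $k$-jets of maps $A\to\X(\Pi)$.

The map $(F_1,\dots,F_r):\X(\Pi)\to\C^r$ is dominant. It is therefore a submersion on a dense open set, and it induces a dominant map of jet spaces. By Theorem \ref{thm:D}, the $k$-jets of $(F_1,\dots,F_r)\circ\hol$ are Zariski dense among all $k$-jets of maps $A\to\C^r$, for every $k$. This is the asserted independence.

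The remarks following the statement of the theorem are consequences of Lemma \ref{lem:half} and the countability in (O1). \qed

\subsection{Proof of Theorem \ref{thm:C}}

Every nonzero $\phi\in Q(X)$ is a leading term of $Q(X)$, and so also of $\Conn(X)$. By Theorem \ref{thm:exceptional} and Lemma \ref{lem:half}, we can choose $\phi\in Q(X)$ with simple zeros outside $\E_k$. Now apply Theorem \ref{thm:D} to $A=Q(X)$, on which $\Omega_\dR$ vanishes, and to $A=\Conn(X)$. \qed

\end{document}
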